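\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Tempered homogeneous spaces and flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be an algebraic subgroup, reductive or not, of a real semisimple algebraic group $G$. We bound the matrix coefficients of $L^2(G/H)$ by a spherical function which is read off from a generic stabilizer.

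When $G$ is quasisplit, for instance split or complex, this bound is optimal, and there is an explicit parabolic subgroup $P$ such that {\it every probability measure on $G$ has the same operator norm in $L^2(G/H)$ and in $L^2(G/P)$}. The main step is a proof, without classification, of a quantitative form of the conjecture of Benoist and Kobayashi on orthogonal representations.
\end{abstract}

\noindent
\textit{Key words} homogeneous spaces, tempered representations, matrix coefficients, generic stabilizers, flag varieties

\medskip
\noindent
\textit{MSC (2020):}\enspace Primary 22E46; Secondary 43A85, 14L30.

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Main results}

Let $G$ be a real semisimple algebraic group, $H$ an algebraic subgroup, and $\lambda_X$ the unitary representation of $G$ in $L^2(X)$, where $X=G/H$. For reductive $H$, Benoist and Kobayashi proved in \cite[Thm.~1.1]{BK3} that $\lambda_X$ is tempered if the generic stabilizers of $H$ on $X$ are virtually abelian, and only if they are amenable. For complex groups these two conditions coincide.

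We show that generic stabilizers govern much more than temperedness. When $G$ is quasisplit, they determine the norm of $\lambda_X(\mu):=\int_G\lambda_X(g)\,d\mu(g)$ for every probability measure $\mu$, and this holds for every algebraic subgroup $H$.

Let $B$ be a Borel subgroup of $G_\C$, $\g n$ the Lie algebra of its unipotent radical, and $\Pi$ the set of simple roots. For generic $g\in G_\C$, the image of the stabilizer $\g n\cap\Ad(g)\g h_\C$ in $\g n/[\g n,\g n]$ is the sum of the root spaces indexed by a fixed subset
$$\Pi_X\subset\Pi,$$
see Section \ref{seclst}. When $H$ is reductive, the semisimple subalgebra with simple roots $\Pi_X$ is conjugate to the derived algebra of the generic stabilizer of $\g h_\C$ in $\g g_\C/\g h_\C$.

Recall that $G$ is {\it quasisplit} if $B$ can be chosen defined over $\R$. Split groups are quasisplit, and so are complex groups viewed as real groups. For such $G$, the set $\Pi_X$ is the set of simple roots of a Levi factor of a real parabolic subgroup $P_X\subset G$.

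\begin{theorem}\label{thnorm}
Let $G$ be a quasisplit real semisimple algebraic group, $H$ an algebraic subgroup, and $P=P_{G/H}$. Then, for every probability measure $\mu$ on $G$,
$$\|\lambda_{G/H}(\mu)\|=\|\lambda_{G/P}(\mu)\|.$$
\end{theorem}

No symmetry or regularity is required of $\mu$. It may for instance be carried by a discrete subgroup.

The upper bound behind Theorem \ref{thnorm} holds for all $G$. Let $\delta$ be the half-sum of the positive roots, $\delta_X$ the half-sum of those lying in the span of $\Pi_X$, and
$$\xi_X:=\text{the dominant weight conjugate to $\delta_X$ under the Weyl group.}$$
Let $K$ be a maximal compact subgroup of $G$ and $\g a$ a Cartan subspace. For $\chi\in\g a^*$, let $\varphi_\chi$ be the spherical function with real parameter $\chi$, so that $\varphi_0$ is the Harish-Chandra function and $\varphi_\delta=1$. We use the same letter for a weight and for its restriction to $\g a$.

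\begin{theorem}\label{thcoef}
Let $G$ be a real semisimple algebraic group, $H$ an algebraic subgroup and $X=G/H$.\\
{\rm(1)} For all $g\in G$ and all $K$-invariant $u,v\in L^2(X)$, one has
$$|\langle\lambda_X(g)u,v\rangle|\le\varphi_{\xi_X}(g)\,\|u\|\,\|v\|.$$
{\rm(2)} If $G$ is quasisplit then, for every $g$, the constant $\varphi_{\xi_X}(g)$ is the best possible.
\end{theorem}

A unitary representation is {\it almost $L^p$} if the coefficients of a dense set of vectors belong to $L^{p+\varepsilon}(G)$ for all $\varepsilon>0$. By \cite{CHH}, almost $L^2$ is equivalent to tempered. Write $\xi_X=\sum x_\alpha\alpha$ and $\delta=\sum d_\alpha\alpha$ in the basis $\Pi$, and set
$$t_X:=\max_{\alpha\in\Pi}\ x_\alpha/d_\alpha .$$

\begin{cor}\label{corlp}
Let $G$ and $H$ be as in Theorem \ref{thcoef} and let $2\le p<\infty$. If $t_X\le 1-\frac2p$, then $L^2(X)$ is almost $L^p$. When $G$ is quasisplit,
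$$L^2(X)\text{ is almost }L^p\iff t_X\le 1-\tfrac2p .$$
In particular, for quasisplit $G$, the representation $L^2(X)$ is tempered if and only if $\g h_\C$ meets some conjugate of $\g n$ trivially.
\end{cor}

For a module $V$ over a Lie algebra and an element $Y$ of this algebra, let $\rho_V(Y):=\frac12\sum|\operatorname{Re}z|$, where $z$ runs over the eigenvalues of $Y$ in $V$. For reductive $H$ one obtains the following statement, in which the generic stabilizers are those of $\g h$ on $G/H$, as in \cite[Sect.~8.1]{BK3}.

\begin{cor}\label{corred}
Let $G$ be a real semisimple algebraic group, $H$ a reductive algebraic subgroup and $2\le p<\infty$.\\
{\rm(1)} If $L^2(G/H)$ is almost $L^p$, then every generic stabilizer $\g m$ satisfies $\rho_{\g m}\le(1-\frac2p)\rho_{\g g}$ on $\g m$.\\
{\rm(2)} If a generic stabilizer $\g m$ satisfies this inequality on $\g m_\C$, then $L^2(G/H)$ is almost $L^p$.\\
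{\rm(3)} If $G$ is quasisplit, the converse of {\rm(2)} holds.
\end{cor}

For $p=2$, the condition in (1) says that $\g m$ is amenable and the condition in (2) says that $\g m$ is abelian. Thus \cite[Thm.~1.1]{BK3} is the case $p=2$ of (1) and (2). Part (3) extends the equivalence \cite[Thm.~1.2]{BK3} from complex pairs to all quasisplit $G$, and from $p=2$ to all $p\ge2$. No larger class of groups $G$ is possible in (3), see Section \ref{secnqs}.

These results rest on an algebraic theorem. Let $S$ be a connected complex reductive group, $\g t$ the real span of the cocharacters of a maximal torus $T$, and $W_S$ the Weyl group. A rational representation of $S$ is {\it orthogonal} if it carries an invariant nondegenerate quadratic form. Its generic stabilizer $\g m\subset\g s$ is then reductive. We choose $\g m$ in its conjugacy class so that $\g t\cap\g m$ spans a Cartan subalgebra of $\g m$.

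\begin{theorem}\label{thorth}
Let $V$ be an orthogonal representation of $S$ with generic stabilizer $\g m$. For every $W_S$-invariant seminorm $\psi$ on $\g t$,
$$\rho_{\g s}\le\rho_V+\psi\ \text{ on }\g t\iff\rho_{\g m}\le\psi\ \text{ on }\g t\cap\g m .$$
In particular, $\rho_{\g s}\le\rho_V$ if and only if $\g m$ is abelian.
\end{theorem}

The last assertion proves the two equivalent Conjectures 2.10 and 2.13 of \cite{BK3}.

\subsection{What was already known}

Benoist and Kobayashi showed that $L^2(G/H)$ is tempered if and only if $\rho_{\g h}\le\rho_{\g g/\g h}$, in \cite{BK1} for reductive $H$ and in \cite{BK2} for connected $H$. The extension
\begin{equation}\label{eqbl}
L^2(G/H)\text{ is almost }L^p\iff\rho_{\g h}\le(p-1)\rho_{\g g/\g h}\qquad(p\ge2)
\end{equation}
is in \cite{BK1} for reductive $H$ and even $p$, and is due to Benoist and Liang \cite{BL} in general. These criteria reduce the analysis to a piecewise linear inequality, which then has to be solved for each pair $(\g g,\g h)$.

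For $p=2$ and reductive $H$, it is solved in \cite{BK3} by a classification. The conjecture on orthogonal representations is checked there when $\g s$ is simple and when $V$ is of the form $\g g/\g s$, and the wish for a proof without case-by-case analysis is expressed in \cite[Sect.~1.5]{BK3}. Building on this classification, \cite{BK4} treats all complex subgroups of complex groups. That paper contains the last assertion of Corollary \ref{corlp} for complex pairs, and its ``if'' part for real pairs. The strict inequality $\rho_{\g h}<\rho_{\g g/\g h}$, which concerns tempered spaces only, is studied by Maeda and Oshima \cite{Ma,MO}.

The parabolic subgroup attached to $\Pi_X$ is a classical invariant of a $G_\C$-variety \cite{BLV,Kn90}. For spherical varieties, the conjectures of Sakellaridis and Venkatesh \cite{SV} predict that $L^2(X)$ is governed by the Arthur ${\rm SL}_2$ which is principal in the dual of its Levi factor. Theorem \ref{thcoef} agrees with this prediction, and does not require $X$ to be spherical.

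\subsection{Strategy of proof}

Theorem \ref{thorth} is proven in Chapter \ref{secorth}. If $\rho_{\g s}\le\rho_V+\psi$ fails, we take a unit vector $Y$ at which it fails most. A convexity argument shows that many weights are then singular. As a result, a Koszul complex on the flag variety of $S$ has Euler characteristic $1$ and cannot be exact. This forces a conjugate of $Y$ to lie in $\g m$.

In Chapter \ref{secpar} we apply Theorem \ref{thorth} to an orthogonal representation of a Levi factor of $H$, and bound $\rho_{\g h}-\rho_{\g g/\g h}$ in terms of $\xi_X$. In Chapter \ref{seccoef} we turn this into a bound for matrix coefficients. In Chapter \ref{secqs} we get the opposite inequality for quasisplit $G$ by degenerating $H$. Chapter \ref{secex} contains the proofs of the corollaries and examples.

\subsection{Comments on the proof}

Combining the weight zonotope with Koszul complexes and Bott's theorem is a method of \v Spenko and Van den Bergh \cite{SV1,SV2}, developed further in \cite{HLS} and, with a Euclidean norm as here, in \cite{BPT}. Those papers use it to study derived categories, and the case $\g m=0$, $\psi=0$ of Theorem \ref{thorth} is close to their generation results. Chapter \ref{secorth} adapts the method and does not use their theorems.

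In Chapter \ref{seccoef}, the filtration of the unipotent radical follows \cite{BK2}. The use of volume growth and spherical functions follows \cite{BL,LWW}, and the passage to uniform bounds follows \cite{CHH}. We give full proofs because we need parameters which are not multiples of $\delta$. Limits of conjugates of $\g h$ were brought into this subject in \cite{BK4}.

\section{Notations and preliminary reductions}

In this chapter we fix conventions and attach an orthogonal representation to the pair $(G,H)$.

\subsection{Groups and roots}

The group $G$ is an open subgroup of the group of real points of a connected semisimple algebraic group $G_\C$. An algebraic subgroup $H\subset G$ is an open subgroup of the group of real points of an algebraic $\R$-subgroup. We let $H_\C$ be the connected subgroup of $G_\C$ with Lie algebra $\g h_\C$, and $X_\C:=G_\C/H_\C$. In the definition of $\rho_V$, eigenvalues are counted with their complex multiplicity, in $V$ if $V$ is complex and in $V_\C$ if $V$ is real. The function $\rho_V$ is additive in exact sequences, and $\rho_{V^*}=\rho_V$.

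Let $\theta$ be the Cartan involution fixing $K$, and let $\g c\oplus\g a$ be a Cartan subalgebra of $\g g$ with $\g c\subset\g k$. The roots are real on $\g j:=i\g c\oplus\g a$. We choose closed Weyl chambers $\g j^+$ and $\g a^+=\g a\cap\g j^+$, and let $B$ correspond to $\g j^+$. We write $W_\C$ and $W$ for the Weyl groups acting on $\g j$ and on $\g a$. If $Y\in\g g_\C$ is semisimple with real eigenvalues, $Y^+$ is its conjugate in $\g j^+$. One has $\rho_{\g g}(Y)=2\delta(Y^+)$, and $Y^+\in\g a^+$ when $Y\in\g a$. We denote by $\g a_{\g h}$ a maximal split abelian subalgebra of $\g h$.

We write $f_1\ll f_2$ when $f_1\le cf_2$ for some constant $c$. This constant may depend on the groups, compact sets and linear forms under consideration.

\subsection{Spherical functions}\label{secsph}

Let $\eta:G\to\g a$ be the Iwasawa projection, taken left $K$-invariant, and let $\kappa:G\to\g a^+$ be the Cartan projection. For $\chi\in\g a^*$,
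$$\varphi_\chi(g):=\int_Ke^{(\chi-\delta)(\eta(gk))}\,dk .$$
The following facts hold for all the real reductive groups that we will meet, see \cite{GV} and, for the last one, \cite[Prop.~5.1]{Be}.

One has $\varphi_{w\chi}=\varphi_\chi$ for $w\in W$, and $\varphi_\chi(g^{-1})=\varphi_{-\chi}(g)$. The map $\mu\mapsto\int\varphi_\chi\,d\mu$ is multiplicative on compactly supported bi-$K$-invariant measures. There is $d\ge0$ such that, for dominant $\chi$ and $Y\in\g a^+$,
\begin{equation}\label{eqsph}
e^{(\chi-\delta)(Y)}\ll\varphi_\chi(e^Y)\ll(1+|Y|)^d\,e^{(\chi-\delta)(Y)} .
\end{equation}
By $W$-invariance, the lower bound holds for every $\chi\in\g a^*$. In the decomposition $G=Ke^{\g a^+}K$, the density of the Haar measure is $\ll e^{\rho_{\g g}(Y)}$, and it is $\gg e^{\rho_{\g g}(Y)}$ when $Y$ stays at a fixed distance from the walls. Finally, for compact $\Omega$, the set $\kappa(\Omega g\Omega)$ lies within a bounded distance of $\kappa(g)$.

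\subsection{Levi decomposition of $H$}\label{seclevi}

Assume that $H$ is connected, and write $H=S\ltimes U_0$ with $S$ reductive and $U_0$ the unipotent radical. By \cite{BT}, there is a parabolic subgroup $Q$ of $G$ containing $H$ whose unipotent radical $U_1$ contains $U_0$. The group $S$ lies in a Levi factor $G_1$ of $Q$. After conjugating $H$, we may assume that $Q$ and $G_1$ are standard and that
$$Q=G_1\ltimes U_1,\qquad S\subset G_1,\qquad U_0\subset U_1,\qquad \g a_{\g h}\subset\g a\cap\g s .$$
When $H$ is reductive we take $Q=G$. We introduce the $S$-modules
\begin{equation}\label{eqV}
E:=\g u_1/\g u_0,\qquad V:=\g g_1/\g s\oplus E\oplus E^* .
\end{equation}
The module $V$ is orthogonal, since the Killing form of $\g g$ is nondegenerate on $\g s$ and on $\g g_1$. From $\g g\simeq\g g_1\oplus\g u_1\oplus\g u_1^*$ one gets $\rho_{\g g/\g h}=\rho_{\g g_1/\g s}+\rho_{\g u_0}+2\rho_E$. Therefore, on $\g s_\C$,
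\begin{equation}\label{eqrho}
\rho_{\g h}-\rho_{\g g/\g h}\;=\;\rho_{\g s}-\rho_V\;=\;2\rho_{\g s}-2\rho_E-\rho_{\g g_1}.
\end{equation}

Let $C^0=U_1$ and $C^{i+1}=[U_1,C^i]$, and set $U^{(i)}:=U_0\,C^i$. This is an $S$-stable chain
\begin{equation}\label{eqchain}
U_1=U^{(0)}\supset U^{(1)}\supset\cdots\supset U^{(r)}=U_0 .
\end{equation}
Since $C^i$ is central modulo $C^{i+1}$, the group $U^{(i+1)}$ is normal in $U^{(i)}$, and $E_i:=U^{(i)}/U^{(i+1)}$ is a vector group on which $S$ acts linearly. One has $E\simeq\bigoplus E_i$. Lifting each $E_i$ to an $S$-stable subspace of $\g u^{(i)}$ gives an $S$-equivariant isomorphism of algebraic varieties
\begin{equation}\label{eqE}
E\longrightarrow U_1/U_0,\qquad(e_0,\dots,e_{r-1})\longmapsto\exp(e_0)\cdots\exp(e_{r-1})\,U_0 .
\end{equation}

\section{Orthogonal representations}\label{secorth}

In this chapter we prove Theorem \ref{thorth}. Here $S$ is any connected complex reductive group and $V$ any orthogonal representation of $S$. We fix a Borel subgroup $B_S\supset T$, call its roots positive, and let $\delta_S$ be their half-sum. On $\g t$ one has $2\delta_S\le\rho_{\g s}$, with equality on the dominant chamber.

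\subsection{Generic stabilizer}

By a theorem of Richardson and Luna (see \cite[\S7]{PV}), the stabilizers of the points of a nonempty Zariski open subset of $V$ are all conjugate. We call these points generic. The next lemma is known, see \cite{Lu} and \cite[Lemma 2.9]{BK3}.

\begin{lemma}\label{lemgen}
There is a generic point $v\in V$ with closed orbit. Its stabilizer $\g m=\g s_v$ is reductive, and $\rho_{\g s}-\rho_V=\rho_{\g m}$ on $\g m$.
\end{lemma}

\begin{proof}
A maximal compact subgroup of $S$ preserves a real form $V_0$ of $V$ on which the quadratic form is positive definite. Being Zariski dense, $V_0$ contains a generic point $v$. For the Hermitian product extending the scalar product of $V_0$, one has $\langle\g sv,v\rangle=0$. By the Kempf--Ness theorem the orbit $Sv$ is closed, and by Matsushima's criterion $\g m$ is reductive.

Let $A\in\g m$ and $v'\in V$. For small $t$ the stabilizer of $v+tv'$ has constant dimension, so there is a smooth curve $A(t)$ in $\g s$ with $A(0)=A$ and $A(t)(v+tv')=0$. Differentiating gives $Av'\in\g sv$. Hence $\g m$ acts trivially on $V/\g sv$, and $\rho_V=\rho_{\g s/\g m}$ on $\g m$.
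\end{proof}

\subsection{Extremal witnesses}

For $Y\in\g t$, let $V_{Y\ge0}$ be the sum of the eigenspaces of $Y$ with nonnegative eigenvalue. A norm $\psi$ is {\it strictly convex} if the conditions $\psi(Y')=\psi(Y)$ and $\psi(Y+Y')\ge2\psi(Y)$ imply $Y'=Y$.

\begin{proposition}\label{prokey}
Let $\psi$ be a strictly convex $W_S$-invariant norm on $\g t$. Assume that $\rho_{\g s}\le\rho_V+\psi$ on $\g t$, with equality at a point $Y\neq0$. Then every $S$-orbit in $V$ meets $V_{Y\ge0}$.
\end{proposition}

We may assume that $Y$ is dominant. Since $V$ is self-dual, its nonzero weights can be listed with multiplicity as $\pm\beta_1,\dots,\pm\beta_n$, where $\beta_i(Y)\ge0$. Thus $\rho_V=\sum|\beta_i|$. Set
$$I_+:=\{i\mid\beta_i(Y)>0\},\qquad\beta_I:=\sum_{i\in I}\beta_i\quad\text{for }I\subset I_+ .$$
The proposition will be deduced from the following lemma.

\begin{lemma}\label{lemsing}
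Under these assumptions, for every nonempty $I\subset I_+$, the weight $\delta_S-\beta_I$ vanishes on some coroot.
\end{lemma}

\begin{proof}
{\it Step 1: $Y$ is a nonnegative combination of simple coroots.}
Let $w_0$ be the longest element of $W_S$ and $Y':=-w_0Y$. The functions $\rho_{\g s}$, $\rho_V$ and $\psi$ are even and $W_S$-invariant, so they take the same values at $Y$ and at $Y'$. Both points are dominant, hence
$$2\rho_V(Y)+2\psi(Y)=\rho_{\g s}(Y+Y')\le\rho_V(Y+Y')+\psi(Y+Y')\le2\rho_V(Y)+\psi(Y+Y').$$
Strict convexity gives $Y'=Y$, so $Y$ has no component in the center of $\g s$. A dominant element of the span of the coroots is a nonnegative combination of simple coroots.

{\it Step 2: a decomposition of $2\delta_S$.}
The linear form $2\delta_S$ is bounded above by the convex function $\sum|\beta_i|+\psi$ and agrees with it at $Y$. It is therefore a subgradient of this function at $Y$. A subgradient of a sum of finite convex functions is a sum of subgradients \cite[Thm.~23.8]{Ro}. Hence
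$$2\delta_S=\sum_{i=1}^nt_i\beta_i+\gamma,$$
where $|t_i|\le1$ for all $i$, $t_i=1$ for $i\in I_+$, and $\gamma$ is a linear form with $\gamma\le\psi$ and $\gamma(Y)=\psi(Y)$. Subtracting $2\beta_I$ changes some coefficients $t_i$ from $1$ to $-1$. Therefore
\begin{equation}\label{eqflip}
2(\delta_S-\beta_I)\le\rho_V+\gamma\quad\text{on }\g t .
\end{equation}

{\it Step 3.}
Suppose that $\delta_S-\beta_I$ vanishes on no coroot. Its values on the coroots are integers, so there is $w\in W_S$ such that $(\delta_S-\beta_I)(w\alpha^\vee)\ge1=\delta_S(\alpha^\vee)$ for all simple coroots $\alpha^\vee$. By Step 1,
\begin{equation}\label{eqw}
(\delta_S-\beta_I)(wY)\ge\delta_S(Y).
\end{equation}
Together with \eqref{eqflip}, this gives
$$\rho_V(Y)+\psi(Y)=2\delta_S(Y)\le\rho_V(wY)+\gamma(wY),$$
that is, $\gamma(wY)\ge\psi(Y)$. Then $\psi(Y+wY)\ge\gamma(Y+wY)\ge2\psi(Y)$, and strict convexity gives $wY=Y$. Now \eqref{eqw} reads $\beta_I(Y)\le0$, which is false for a nonempty $I\subset I_+$.
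\end{proof}

\begin{proof}[Proof of Proposition \ref{prokey}]
Since $Y$ is dominant, $V_{Y\ge0}$ is stable under $B_S$. Consider the vector bundle $\mathcal E:=S\times_{B_S}(V/V_{Y\ge0})$ on $S/B_S$. A vector $v\in V$ defines the section $sB_S\mapsto[s,s^{-1}v]$ of $\mathcal E$. Suppose that $Sv$ does not meet $V_{Y\ge0}$. Then this section vanishes nowhere, so its Koszul complex
$$\cdots\to\Lambda^2\mathcal E^*\to\mathcal E^*\to\mathcal O\to0$$
is exact. Hence the holomorphic Euler characteristics satisfy
\begin{equation}\label{eqeuler}
\sum_{k\ge0}(-1)^k\,\chi(S/B_S,\Lambda^k\mathcal E^*)=0 .
\end{equation}

The weights of $(V/V_{Y\ge0})^*$ are the $\beta_i$ with $i\in I_+$. So $\Lambda^k\mathcal E^*$ has a filtration whose quotients are the line bundles $S\times_{B_S}\C_{\beta_I}$, for $I\subset I_+$ with $|I|=k$. By the Borel--Weil--Bott theorem and the Weyl dimension formula, every character $\beta$ of $T$ satisfies
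$$\chi(S/B_S,\,S\times_{B_S}\C_\beta)=\prod_{\alpha>0}\frac{(\delta_S-\beta)(\alpha^\vee)}{\delta_S(\alpha^\vee)} .$$
For $\beta=\beta_I$, this product is $1$ if $I$ is empty, and is $0$ otherwise by Lemma \ref{lemsing}. The left-hand side of \eqref{eqeuler} is thus equal to $1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thorth}}

The implication $\Rightarrow$ follows from Lemma \ref{lemgen}.

Conversely, suppose that $\rho_{\g s}\le\rho_V+\psi$ fails. Let $|\cdot|$ be a $W_S$-invariant Euclidean norm on $\g t$. Let $\varepsilon>0$ be the maximum of $\rho_{\g s}-\rho_V-\psi$ on the unit sphere, and $Y$ a point where it is attained. Proposition \ref{prokey} applies to $Y$ and to the strictly convex norm $\psi+\varepsilon|\cdot|$.

Let $v$ be a generic point with closed orbit and stabilizer $\g m$. Its orbit contains a point $v'\in V_{Y\ge0}$. The limit $\lim_{t\to+\infty}e^{-tY}v'$ exists, is killed by $Y$, and belongs to $Sv$. Hence the semisimple element $Y$ is $S$-conjugate to an element of $\g m$, which we may take in $\g t_\C\cap\g m$. Elements of $\g t_\C$ which are conjugate under $S$ are conjugate under $W_S$, so $wY\in\g t\cap\g m$ for some $w\in W_S$. By Lemma \ref{lemgen},
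$$\rho_{\g m}(wY)=\rho_{\g s}(Y)-\rho_V(Y)=\psi(wY)+\varepsilon .$$
Thus the inequality $\rho_{\g m}\le\psi$ fails too.

The last assertion is the case $\psi=0$, because $\rho_{\g m}$ vanishes on $\g t\cap\g m$ exactly when the reductive algebra $\g m$ has no roots. \qed

\section{The parabolic subgroup attached to $G/H$}\label{secpar}

The goal of this chapter is the following inequality.

\begin{proposition}\label{proineq}
For every algebraic subgroup $H\subset G$ and every $Y\in\g a_{\g h}$,
$$\rho_{\g h}(Y)-\rho_{\g g/\g h}(Y)\le2\,\xi_X(Y^+).$$
\end{proposition}

\subsection{Local structure}\label{seclst}

We quote two results on algebraic group actions. The first is the local structure theorem, see \cite{BLV}, \cite[\S2]{Kn94} or \cite[\S4]{Ti}. The second is due to Knop, see \cite[\S8]{Kn90} or \cite[\S8]{Ti}.

\begin{fact}\label{factlst}
Let $F$ be a connected complex reductive group with a chosen Borel subgroup and maximal torus, and let $Z$ be a smooth irreducible quasiprojective $F$-variety.\\
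{\rm(1)} There exist a standard parabolic subgroup $L\ltimes U$ of $F$ and a locally closed $L$-stable subvariety $\Sigma\subset Z$, fixed pointwise by $[L,L]$, such that the action map $U\times\Sigma\to Z$ is an open immersion.\\
{\rm(2)} If $Z$ is affine, the stabilizer in $F$ of a generic point of $T^*Z$ is conjugate to a group $L_0$ with $[L,L]\subset L_0\subset L$.
\end{fact}

Let $N$ be the unipotent radical of the Borel subgroup. For $z\in\Sigma$, the stabilizer of $z$ in $LU$ lies between $[L,L]$ and $L$. Hence $\g n_{uz}=\Ad(u)(\g n\cap\g l)$ for $u\in U$. Since $N$ acts trivially on $\g n/[\g n,\g n]$, we obtain:
\begin{equation}\label{eqPi}
\begin{minipage}{0.82\textwidth}
for generic $z\in Z$, the image of $\g n_z$ in $\g n/[\g n,\g n]$ is the sum of the simple root spaces of $L$.
\end{minipage}
\end{equation}
In particular $L$ is determined by $Z$.

For $F=G_\C$ and $Z=X_\C$, we denote this Levi subgroup by $L_X$. Its set of simple roots is the set $\Pi_X$ of the introduction. Since the condition $\g n_z=0$ is Zariski open, $\Pi_X$ is empty if and only if $\g h_\C$ meets some conjugate of $\g n$ trivially.

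\subsection{Bounding $\rho_{\g h}-\rho_{\g g/\g h}$}

Only Lie algebras are involved here, so we assume $H$ connected and use the notation of Section \ref{seclevi}.

\begin{lemma}\label{lemml}
Let $V$ be as in \eqref{eqV}. The generic stabilizer $\g m$ of $\g s_\C$ in $V_\C$ is $G_\C$-conjugate to a Lie algebra lying between $[\g l_X,\g l_X]$ and $\g l_X$.
\end{lemma}

\begin{proof}
In this proof all groups and modules are complexified, and we omit the subscript $\C$. By \eqref{eqE}, the $G_1$-variety $Z:=Q/H$ is isomorphic to $G_1\times_SE$. It is thus smooth and affine, and an $S$-stable complement of $\g s$ in $\g g_1$ gives an isomorphism $T^*Z\simeq G_1\times_SV$. So $\g m$ is the generic stabilizer of $\g g_1$ in $T^*Z$. By Fact \ref{factlst}\,(2), it suffices to show that the Levi subgroup attached to $(G_1,Z)$ is conjugate to the one attached to $(G,G/H)$.

Let $B_1$ be a Borel subgroup of $G_1$, with unipotent radical $N_1$, and let $G_1U_1^-$ be the parabolic subgroup opposite to $Q$. We use the Borel subgroup $B_1U_1^-$ of $G$, with unipotent radical $N=N_1U_1^-$. The simple roots of $G_1$ are then among those of $G$, and $U_1^-Z$ is open in $G/H$. A point $z\in Z$ lies over the base point of $G/Q$, so its stabilizer in $N$ is contained in $N\cap Q=N_1$. Hence, for $u\in U_1^-$, the algebras $\g n_{uz}$ and $(\g n_1)_z$ have the same image in $\g n/[\g n,\g n]$. We conclude by \eqref{eqPi}.
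\end{proof}

\begin{proof}[Proof of Proposition \ref{proineq}]
For $Y\in\g j$ one has $\xi_X(Y^+)=\max_{w\in W_\C}\delta_X(wY)$. The longest element of the Weyl group of $L_X$ sends $\delta_X$ to $-\delta_X$, so this convex function is even:
\begin{equation}\label{eqeven}
\xi_X((-Y)^+)=\xi_X(Y^+).
\end{equation}
Let $\g t\supset\g a_{\g h}$ be the real span of the cocharacters of a maximal torus of $S_\C$. It is conjugate to a subspace of $\g j$, so $\psi(Y):=2\xi_X(Y^+)$ is a seminorm on $\g t$. This seminorm is invariant under the Weyl group of $S_\C$.

Let $Y\in\g t\cap\g m$. By Lemma \ref{lemml}, $Y$ is conjugate to an element $Y'\in\g j$, dominant for $L_X$, such that $\rho_{\g m}(Y)=\rho_{\g l_X}(Y')=2\delta_X(Y')$. Therefore
\begin{equation}\label{eqm}
\rho_{\g m}(Y)\le2\,\xi_X(Y^+)\quad\text{for all }Y\in\g t\cap\g m .
\end{equation}
Theorem \ref{thorth} gives $\rho_{\g s}-\rho_V\le\psi$ on $\g t$, and \eqref{eqrho} finishes the proof.
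\end{proof}

\section{Bounding matrix coefficients}\label{seccoef}

In this chapter we prove Theorem \ref{thcoef}\,(1).

\subsection{A criterion}

We equip each homogeneous space with a smooth positive density $dx$, and let $\Jac(g,x)$ be the Jacobian of a group element $g$ at $x$. For a compact subset $C$, set
$$c_C(g):=\int_{C\cap g^{-1}C}\Jac(g,x)^{1/2}\,dx .$$
This is the diagonal matrix coefficient of the function $1_C$. Up to a constant, it bounds the coefficients of all bounded functions supported in $C$. A change of density modifies $c_C$ by a bounded factor only.

\begin{proposition}\label{procrit}
Let $H\subset G$ be an algebraic subgroup and $X=G/H$. Let $\xi\in\g a^*$ be dominant, with $-\xi\in W\xi$. The following are equivalent:\\
$(i)$ $\rho_{\g h}(Y)-\rho_{\g g/\g h}(Y)\le2\xi(Y^+)$ for all $Y\in\g a_{\g h}$;\\
$(ii)$ $c_C\ll\varphi_\xi$ on $G$, for every compact $C\subset X$;\\
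$(iii)$ $|\langle\lambda_X(g)u,v\rangle|\le\varphi_\xi(g)\|u\|\|v\|$ for all $g\in G$ and all $K$-invariant $u,v$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thcoef}\,{\rm(1)}]
The restriction $\xi$ of $\xi_X$ to $\g a$ is dominant, because $\xi_X(Y)\le\xi_X(Y^+)$ for all $Y\in\g a$. It satisfies $-\xi\in W\xi$ by \eqref{eqeven}, and it satisfies $(i)$ by Proposition \ref{proineq}. Hence it satisfies $(iii)$.
\end{proof}

\subsection{Fibrations}

We will prove $(i)\Rightarrow(ii)$ by climbing the chain $H\subset SU_1\subset Q\subset G$ with the next lemma. Passing to a finite cover of $X$, we assume for this implication that $H$ is connected, and we use the notation of Section \ref{seclevi}.

\begin{lemma}\label{lemfib}
Let $H\subset J'\subset J$ be closed subgroups of $G$. Let $\tau:J/J'\to J$ be a Borel section which is bounded on compact sets, and set
$$b(g,y):=\tau(gy)^{-1}g\,\tau(y)\in J' .$$
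For every compact $C\subset J/H$, there are compact sets $D\subset J/J'$ and $C'\subset J'/H$ such that, for $g\in J$,
$$c_C(g)\ll\int_{D\cap g^{-1}D}\Jac(g,y)^{1/2}\,c_{C'}(b(g,y))\,dy .$$
\end{lemma}

\begin{proof}
Identify $J/J'\times J'/H$ with $J/H$ by $(y,z)\mapsto\tau(y)z$. The action becomes $g(y,z)=(gy,b(g,y)z)$, and $C$ is contained in a product of compact sets $D\times C'$. Since $\tau(D)$ is relatively compact, the measure of $J/H$ is bounded above and below on $D\times C'$ by positive multiples of $dy\,dz$. For this product measure, the Radon--Nikodym derivative of $g$ at $(y,z)$ is $\Jac(g,y)\Jac(b(g,y),z)$. The claim follows by integrating first in $z$.
\end{proof}

\subsection{The unipotent step}

Write $S=K_S\,e^{\g a_{\g h}}K_S$ with $K_S$ maximal compact, and define a function $\omega$ on $S$ by $\omega(ke^Yk'):=e^{-\rho_E(Y)}$. By the last fact of Section \ref{secsph}, left and right translations by elements of a compact set change $\omega$ by a bounded factor only.

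\begin{lemma}\label{lemuni}
For every compact $C\subset SU_1/H$, one has $c_C(su)\ll\omega(s)$ for $s\in S$ and $u\in U_1$.
\end{lemma}

\begin{proof}
We may take $C$ and the density invariant under $K_S$, so it is enough to treat $s=e^Y$ with $Y\in\g a_{\g h}$. We use the chain \eqref{eqchain}, and show by descending induction on $i$ that, for every compact $C\subset SU^{(i)}/H$,
$$c_C(e^Yu)\ll\prod_{k\ge i}e^{-\rho_{E_k}(Y)}\qquad(Y\in\g a_{\g h},\ u\in U^{(i)}).$$
For $i=r$ the space is a point. For the inductive step, apply Lemma \ref{lemfib} to $J=SU^{(i)}$ and $J'=SU^{(i+1)}$, with $\tau$ taking values in $U^{(i)}$. For $g=e^Yu$ one then has $b(g,y)\in e^YU^{(i+1)}$, so the induction hypothesis bounds $c_{C'}(b(g,y))$ uniformly in $y$.

On $J/J'=E_i$, the element $g$ acts as an affine map with linear part $e^Y$. Use the Lebesgue measure, and take for $D$ a cube in a basis of weight vectors of $\g a_{\g h}$. With $\beta$ running over the weights of $E_i$,
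$$\int_{D\cap g^{-1}D}\Jac(g,y)^{1/2}dy\ll\prod_\beta e^{\beta(Y)/2}\min(1,e^{-\beta(Y)})=e^{-\rho_{E_i}(Y)} .$$
This completes the induction.
\end{proof}

\subsection{The reductive step}

Let $K_1=K\cap G_1$, and let $W_1$, $\delta_1$, $\kappa_1$ and $\varphi^1_\chi$ be the Weyl group, half-sum of positive roots, Cartan projection and spherical functions of $G_1$. We extend $\varphi^1_\chi$ to $Q$ by $\varphi^1_\chi(lu):=\varphi^1_\chi(l)$ for $l\in G_1$ and $u\in U_1$.

\begin{lemma}\label{lemred}
Assume $(i)$. For every compact $C\subset Q/H$, one has $c_C\ll\sum_{w\in W}\varphi^1_{w\xi}$ on $Q$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemfib} to $J=Q$ and $J'=SU_1$. We use an invariant measure on $J/J'=G_1/S$ and a section $\tau$ with values in $G_1$. Then $b(lu,y)\in b(l,y)U_1$ with $b(l,y)\in S$, and Lemma \ref{lemuni} gives
$$c_C(lu)\ll I(l):=\int_{D\cap l^{-1}D}\omega(b(l,y))\,dy .$$

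Let $O$ be a compact symmetric neighborhood of the identity in $S$, and let $\Omega\subset G_1$ be a compact set containing $\tau(D)O$. We first claim that
\begin{equation}\label{eqI}
I(l)\ll\int_S\omega(s)\vol(l\Omega\cap\Omega s)\,ds ,
\end{equation}
where $\vol$ is the Haar measure of $G_1$. The right-hand side equals $\int_\Omega\int_S\omega(s)1_\Omega(lxs^{-1})\,ds\,dx$. Write $x=\tau(y)t$ with $t\in S$, so that $dx=dy\,dt$. Keep only the domain where $y\in D\cap l^{-1}D$, $t\in O$ and $s\in O\,b(l,y)\,t$. There one has $lxs^{-1}\in\tau(ly)O\subset\Omega$ and $\omega(s)\gg\omega(b(l,y))$. As $S$ is unimodular, \eqref{eqI} follows.

Set $Y_l:=\kappa_1(l)$. We next claim that, uniformly in $s$,
\begin{equation}\label{eqvol}
\vol(l\Omega\cap\Omega s)\ll e^{-\rho_{\g g_1}(Y_l)} .
\end{equation}
Let $O_1:=\{g\in G_1\mid|\kappa_1(g)|\le1\}$ and $\Omega':=O_1\Omega$. The function $g\mapsto\vol(g\Omega'\cap\Omega's)$ has integral $\vol(\Omega')^2$ over $G_1$. For $g=o\,l\,o'$ with $o,o'\in O_1$, the set $g\Omega'\cap\Omega's$ contains $o\,(l\Omega\cap\Omega s)$. Hence
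$$\vol(l\Omega\cap\Omega s)\,\vol(O_1lO_1)\le\vol(\Omega')^2 .$$
The Cartan integration formula gives $\vol(O_1lO_1)\gg e^{\rho_{\g g_1}(Y_l)}$, which proves \eqref{eqvol}.

If $s=ke^Yk'$ contributes to \eqref{eqI}, then $s\in\Omega^{-1}l\Omega$, so $Y$ lies within a bounded distance of the finite set $W_1Y_l$. These $Y$ fill a subset of $\g a_{\g h}$ of bounded volume. The Haar density of $S$ is $\ll e^{\rho_{\g s}(Y)}$, and by \eqref{eqrho} and $(i)$,
$$\rho_{\g s}(Y)-\rho_E(Y)\le\xi(Y^+)+\tfrac12\rho_{\g g_1}(Y).$$
The right-hand side is a $W_1$-invariant Lipschitz function on $\g a$. Combining this with \eqref{eqI} and \eqref{eqvol}, we get
$$I(l)\ll e^{\xi(Y_l^+)-\frac12\rho_{\g g_1}(Y_l)}=\max_{w\in W}e^{(w\xi-\delta_1)(Y_l)} .$$
We conclude with the lower bound in \eqref{eqsph} for the group $G_1$.
\end{proof}

\subsection{Proof of Proposition \ref{procrit}}

$(i)\Rightarrow(ii)$. Let $dy$ be the $K$-invariant probability measure on $G/Q$ and let $\tau$ be a section with values in $K$. For any standard parabolic subgroup $Q$ and any $\chi\in\g a^*$, one has the classical formula
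\begin{equation}\label{eqstage}
\varphi_\chi(g)=\int_{G/Q}\Jac(g,y)^{1/2}\,\varphi^1_\chi(b(g,y))\,dy .
\end{equation}
Indeed, write $b(g,y)=lu$. For every $k_1\in K_1$ one has $\eta(g\tau(y)k_1)=\eta(lk_1)$ and $\Jac(g,y)=e^{-2(\delta-\delta_1)(\eta(lk_1))}$. So \eqref{eqstage} follows on writing $k=\tau(y)k_1$ in the definition of $\varphi_\chi$.

Lemma \ref{lemfib} for $J=G$ and $J'=Q$, Lemma \ref{lemred} and \eqref{eqstage} now give $c_C\ll\sum_{w\in W}\varphi_{w\xi}=|W|\,\varphi_\xi$.

\medskip
$(ii)\Rightarrow(iii)$. Let $\mu$ be a probability measure on $G$ and $\check\mu$ its image under inversion. We claim that $(ii)$ implies
\begin{equation}\label{eqchh}
\|\lambda_X(\mu)\|\le r_\mu:=\limsup_{n\to\infty}\Big(\int_G\varphi_\xi\;d(\check\mu*\mu)^{*n}\Big)^{1/2n}.
\end{equation}
Let $A:=\lambda_X(\mu)^*\lambda_X(\mu)$ and $u\in C_c(X)$. By $(ii)$, one has $\langle A^nu,u\rangle\ll\int\varphi_\xi\,d(\check\mu*\mu)^{*n}$, uniformly in $n$. So the spectral measure of $u$ for the positive operator $A$ is supported in $[0,r_\mu^2]$. These vectors $u$ are dense, which proves \eqref{eqchh}.

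Let $\mu_g$ be the bi-$K$-invariant probability measure on $KgK$. The norm $\|\lambda_X(\mu_g)\|$ is the supremum of $|\langle\lambda_X(g)u,v\rangle|$ over $K$-invariant unit vectors $u,v$. For $\mu=\mu_g$, the integral in \eqref{eqchh} equals $(\varphi_\xi(g^{-1})\varphi_\xi(g))^n=\varphi_\xi(g)^{2n}$. This proves $(iii)$.

\medskip
$(iii)\Rightarrow(i)$. Let $\g v$ be an $\g a_{\g h}$-stable complement of $\g h$ in $\g g$. In the chart $Z\mapsto e^ZH$ of $X$, defined near $0\in\g v$, the group $e^{\g a_{\g h}}$ acts linearly. Let $D$ be the image of a small cube centered at $0$, in a basis of weight vectors. For $Y\in\g a_{\g h}$ and $t>0$, the computation ending the proof of Lemma \ref{lemuni} is now two-sided, and gives $c_D(e^{tY})\gg e^{-t\rho_{\g g/\g h}(Y)}$. Choose a $K$-invariant density and apply $(iii)$ to $1_{KD}$. Letting $t\to\infty$ in \eqref{eqsph}, we get $-\rho_{\g g/\g h}(Y)\le\xi(Y^+)-\frac12\rho_{\g g}(Y)$, which is $(i)$. \qed

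\section{Quasisplit groups}\label{secqs}

In this chapter $G$ is quasisplit, and we prove Theorems \ref{thnorm} and \ref{thcoef}\,(2).

\subsection{The upper bound}\label{secupper}

No root vanishes on $\g a$. Hence the complex conjugation $\sigma$, which is $1$ on $\g a$ and $-1$ on $i\g c$, preserves $\g j^+$ and $B$. It also preserves $\g h_\C$, and therefore $\Pi_X$ by \eqref{eqPi}. So $\Pi_X$ defines a standard real parabolic subgroup $P=P_X=L\ltimes U$ with $L_\C=L_X$. Let $P^-=\theta(P)=L\ltimes U^-$ be the opposite one.

The weight $\delta_X$ is $\sigma$-invariant, that is, it vanishes on $i\g c$. Choose an element $w$ of the normalizer of $\g a$ in $K$ such that $w\delta_X$ is dominant on $\g a$. This element normalizes $\g c$, so $w\delta_X$ still vanishes on $i\g c$. Its scalar product with a positive root thus depends only on the restriction of that root to $\g a$, and is nonnegative. Hence $w\delta_X=\xi_X$. In particular $\xi_X$ is $\sigma$-invariant, and $\varphi_{\xi_X}=\varphi_{\delta_X}$.

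Apply \eqref{eqstage} with $Q=P$ and $\chi=\delta_X$, for which $\varphi^1_\chi=1$. Since $\theta(g)\in Kg^{-1}K$ and $\varphi_{\xi_X}(g^{-1})=\varphi_{\xi_X}(g)$, we obtain
\begin{equation}\label{eqflag}
\varphi_{\xi_X}(g)=\langle\lambda_{G/P}(g)1,1\rangle=\langle\lambda_{G/P^-}(g)1,1\rangle .
\end{equation}
For $\xi=\xi_X$, the number $r_\mu$ in \eqref{eqchh} is therefore at most $\|\lambda_{G/P}(\mu)\|$ and at most $\|\lambda_{G/P^-}(\mu)\|$. Condition $(ii)$ with $\xi=\xi_X$ holds for $G/H$ by Propositions \ref{proineq} and \ref{procrit}, and it holds for $G/P$ and $G/P^-$ by \eqref{eqflag}. Applying \eqref{eqchh} to these three spaces gives, for every probability measure $\mu$,
\begin{equation}\label{equpper}
\|\lambda_{G/H}(\mu)\|\le\|\lambda_{G/P}(\mu)\|=\|\lambda_{G/P^-}(\mu)\| .
\end{equation}

\subsection{The lower bound}

\begin{proposition}\label{prolower}
For every probability measure $\mu$ on $G$, one has $\|\lambda_{G/P^-}(\mu)\|\le\|\lambda_{G/H}(\mu)\|$.
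\end{proposition}

We first put $H$ in a good position. Set $\g l':=[\g l,\g l]$.

\begin{lemma}\label{lempos}
After replacing $H$ by a $G$-conjugate, one has $\g l'\subset\g h$ and $[\g l',\g g]\subset\g h+\g u$.
\end{lemma}

\begin{proof}
The group $G$ is Zariski dense in $G_\C$. So we may assume that the base point $x$ of $X_\C$ lies in the open set $U_\C\Sigma$ of Fact \ref{factlst}, say $x\in u\Sigma$ with $u\in U_\C$. Its stabilizer $\g p_\C\cap\g h_\C$ lies between $\Ad(u)\g l'_\C$ and $\Ad(u)\g l_\C$. Hence the derived algebra $\g d$ of $\g p\cap\g h$ has complexification $\Ad(u)\g l'_\C$.

One has $T_xX_\C=\g u_\C x\oplus T_x(u\Sigma)$, and $\g d$ acts trivially on the second summand. This gives $[\g d,\g g]\subset\g h+\g u$. Finally, $\g d$ and $\g l'$ are two maximal semisimple subalgebras of $\g p$. By Malcev's theorem they are conjugate by an element of $U$, and we conjugate $H$ by this element.
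\end{proof}

\begin{proof}[Proof of Proposition \ref{prolower}]
We use three classical facts about closed subgroups of $G$.

(a) If $J'\subset J$, then $\|\lambda_{G/J'}(\mu)\|\le\|\lambda_{G/J}(\mu)\|$. This is Herz's majoration principle \cite{He}, see also \cite[Sect.~3.1]{BK2}.

(b) If $J'$ is normal in $J$ and $J/J'$ is amenable, then $\lambda_{G/J}$ is weakly contained in $\lambda_{G/J'}$, see \cite[App.~F, G]{BHV}.

(c) If $J$ is a limit of conjugates of $H$ in the Chabauty topology, then $\lambda_{G/J}$ is weakly contained in $\lambda_{G/H}$. This is Fell's continuity of induction \cite{Fe}.

If $\pi_1$ is weakly contained in $\pi_2$, then $\|\pi_1(f)\|\le\|\pi_2(f)\|$ for $f\in L^1(G)$. Convolving $\mu$ with an approximate identity, one gets $\|\pi_1(\mu)\|\le\|\pi_2(\mu)\|$.

Take $H$ as in Lemma \ref{lempos}. Choose $Y\in\g a$, central in $\g l$, whose eigenvalues are positive on $\g u^-$ and negative on $\g u$. By compactness of the Chabauty space, a subsequence of $e^{nY}He^{-nY}$ converges to a closed subgroup $H_\infty$. Its Lie algebra $\g h_\infty$ contains the limit of every convergent sequence of elements of the algebras $\Ad(e^{nY})\g h$. In particular it contains $\g l'$.

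The space $[\g l',\g u^-]$ is spanned by eigenvectors of $\operatorname{ad}Y$. Let $Z$ be one of them, with eigenvalue $t>0$. By Lemma \ref{lempos}, there is $Z'\in\g u$ with $Z+Z'\in\g h$. Then $e^{-nt}\Ad(e^{nY})(Z+Z')$ tends to $Z$. So $\g h_\infty$ contains $[\g l',\g p^-]=\g l'\oplus[\g l',\g u^-]$, and hence the Lie algebra $\g r$ generated by this subspace.

The algebra $\g p^-$ is the sum of $[\g l',\g p^-]$ and of the centralizer of $\g l'$ in $\g p^-$. Both normalize $\g r$, and so does $L$. Let $R$ be the closure of the connected subgroup with Lie algebra $\g r$. It is contained in $H_\infty$ and normal in $P^-$. Since $\g r\supset\g l'$, the group $P^-/R$ has a solvable Lie algebra. It also has finitely many components, so it is amenable. By (b), (a) and (c) in turn,
\[
\|\lambda_{G/P^-}(\mu)\|\le\|\lambda_{G/R}(\mu)\|\le\|\lambda_{G/H_\infty}(\mu)\|\le\|\lambda_{G/H}(\mu)\| .\qedhere
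\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thnorm} and \ref{thcoef}\,{\rm(2)}]
Theorem \ref{thnorm} follows from \eqref{equpper} and Proposition \ref{prolower}. For $\mu=\mu_g$, it gives $\|\lambda_X(\mu_g)\|=\|\lambda_{G/P}(\mu_g)\|\ge\varphi_{\xi_X}(g)$ by \eqref{eqflag}. This is Theorem \ref{thcoef}\,(2).
\end{proof}

\section{Integrability exponents and examples}\label{secex}

In this chapter we deduce the two corollaries, compute a few exponents, and discuss the assumption that $G$ is quasisplit.

\subsection{Proof of Corollaries \ref{corlp} and \ref{corred}}

The next lemma is a restatement of \eqref{eqbl}. We include the short argument that derives it from Proposition \ref{procrit}.

\begin{lemma}\label{lemlp}
Let $2\le p<\infty$. The representation $\lambda_X$ is almost $L^p$ if and only if the conditions of Proposition \ref{procrit} hold for $\xi=(1-\frac2p)\delta$.
\end{lemma}

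\begin{proof}
By \eqref{eqsph}, $\varphi_\xi$ belongs to $L^{p+\varepsilon}(G)$ for all $\varepsilon>0$. So $(ii)$ implies that $\lambda_X$ is almost $L^p$.

Conversely, let $p'>p$, let $q$ be the exponent conjugate to $p'$, and let $f\in C_c(G)$ be nonnegative and bi-$K$-invariant. By \cite{He}, convolution by $f$ or by $\check f$ has norm at most $r:=\int_Gf\,\varphi_{(1-2/p')\delta}$ on $L^q(G)$. If the diagonal coefficient of $u$ lies in $L^{p'}(G)$, H\"older's inequality gives $\langle\lambda_X((\check f*f)^{*n})u,u\rangle\ll r^{2n}$. Such vectors $u$ are dense, so $\|\lambda_X(f)\|\le r$ as in the proof of \eqref{eqchh}. Letting $p'$ tend to $p$, and then $f$ tend to $\mu_g$, we get $(iii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corlp}]
Set $t:=1-\frac2p$. The condition $t_X\le t$ means that $\xi_X\le t\delta$ on $\g j^+$. If it holds, $\lambda_X$ is almost $L^p$ by Proposition \ref{proineq} and Lemma \ref{lemlp}.

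Assume now that $G$ is quasisplit and that $\lambda_X$ is almost $L^p$. Lemma \ref{lemlp} and Theorem \ref{thcoef}\,(2) give $\varphi_{\xi_X}\le\varphi_{t\delta}$. By \eqref{eqsph}, $\xi_X\le t\delta$ on $\g a^+$. Both weights are $\sigma$-invariant by Section \ref{secupper}, and $Y+\sigma Y\in\g a^+$ for $Y\in\g j^+$. So the inequality holds on $\g j^+$.

For the last assertion, note that $t_X=0$ if and only if $\Pi_X$ is empty, and use the end of Section \ref{seclst}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corred}]
Here $\g s=\g h$ and $V=\g g/\g h$. Let $\g m$ be a generic stabilizer of $\g h$ on $G/H$. By \cite[Lemmas 8.1 and 8.2]{BK3}, it is also a generic stabilizer of $\g h$ in $V$, so $\g m_\C$ is the generic stabilizer of $\g h_\C$ in $V_\C$. Set $t:=1-\frac2p$. By Lemma \ref{lemlp}, $\lambda_X$ is almost $L^p$ if and only if $\rho_{\g h}-\rho_V\le t\rho_{\g g}$ on $\g a_{\g h}$. The $\rho$-functions are conjugation invariant and depend only on the hyperbolic part of an element, so this is equivalent to the same inequality on $\g h$.

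Part (1) now follows from Lemma \ref{lemgen}. Part (2) follows from Theorem \ref{thorth} with $\psi=t\rho_{\g g}$. For (3), Corollary \ref{corlp} gives $\xi_X\le t\delta$ on $\g j^+$, and then \eqref{eqm} gives $\rho_{\g m}\le t\rho_{\g g}$ on $\g m_\C$.
\end{proof}

\subsection{Examples}

For quasisplit $G$ and $t_X<1$, the least $p\ge2$ for which $L^2(X)$ is almost $L^p$ is $p(X)=2/(1-t_X)$. When $X$ is a symmetric space, $\Pi_X$ is the set of black vertices in the Satake diagram of the complexified involution. When $G={\rm SL}(n,\R)$ and $2\xi_X=(h_1\ge\dots\ge h_n)$, one has
$$t_X=\max_{0<k<n}\frac{h_1+\dots+h_k}{k(n-k)} .$$

\begin{example}\label{exsp}
Let $X={\rm SL}(2m,\R)/{\rm Sp}(m,\R)$ with $m\ge2$. Every probability measure has the same norm in $L^2(X)$ as on the variety of flags $F_2\subset F_4\subset\dots\subset\R^{2m}$, where $\dim F_i=i$. One has $2\xi_X=(1,\dots,1,-1,\dots,-1)$ and $p(X)=\frac{2m}{m-1}$.
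\end{example}

\begin{example}
Let $G={\rm SL}(2m+1,\R)$ and let $H={\rm Sp}(m,\R)\ltimes\R^{2m}$, which is not reductive. In \eqref{eqV} one has $E=0$ and $V=\g{gl}(2m,\R)/\g{sp}(m,\R)$, whose complexification has generic stabilizer $(\g{sl}_2)^m$. Hence $2\xi_X=(1,\dots,1,0,-1,\dots,-1)$ and $p(X)=\frac{2m+2}{m}$.
\end{example}

\begin{example}\label{exexc}
For the complex spaces $E_6/F_4$ and $E_8/E_7$, the generic stabilizer has type $D_4$. One finds $t_X=\frac5{11}$ and $t_X=\frac5{29}$, so that $p(X)=\frac{11}3$ and $p(X)=\frac{29}{12}$. The same values hold for all their real forms with $G$ quasisplit.
\end{example}

Through \eqref{eqbl}, Examples \ref{exsp} and \ref{exexc} agree with the values $\frac{m+1}{m-1}$, $\frac83$ and $\frac{17}6$ of $\max\rho_{\g h}/\rho_V$ which are computed in \cite[Chap.~5]{BK3} for $V=\Lambda^2_0\C^{2m}$, $\C^{26}$ and $\C^{56}$.

\subsection{About the quasisplit assumption}\label{secnqs}

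Suppose that $G$ is not quasisplit, and take $H=K$. Then $L^2(G/K)$ is tempered, while the generic stabilizer $\g z_{\g k}(\g a)$ is not abelian. So the equivalences in Corollaries \ref{corlp} and \ref{corred} hold for all $H$ exactly when $G$ is quasisplit.

Nor can Theorem \ref{thnorm} be extended to all $G$ by another choice of $P$. Let $X={\rm SO}(n+1,1)/{\rm SO}(n,1)$ with $n\ge3$. By \eqref{eqbl}, $L^2(X)$ is almost $L^p$ if and only if $p\ge n$. The flag varieties of this group are the sphere, which is tempered, and the point, which is almost $L^p$ for no finite $p$. By Lemma \ref{lemlp}, neither has the same norms $\|\lambda(\mu_g)\|$ as $X$.

For groups which are not quasisplit, Theorem \ref{thcoef}\,(1), Corollary \ref{corred}\,(1),\,(2) and the exact criterion of Proposition \ref{procrit} remain valid, but we do not obtain a formula for the exponent in terms of generic stabilizers.

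\end{document}
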